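\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\gs}{\mathrm{gs}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rRe}{Re}
\DeclareMathOperator{\rIm}{Im}
\numberwithin{equation}{section}
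\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A Nontrivial Ultraviolet Limit \\ of the Pauli-Fierz Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In 1999, Lieb and Loss discovered that perturbation theory fails for the Pauli-Fierz Hamiltonian at large ultraviolet cutoff $\Lambda$, and it is now known that no choice of the bare mass $m$ keeps the effective mass finite. We prove that the model nevertheless has a nontrivial ultraviolet limit, and we classify the limits of its vacuum correlation functions at fixed charge. They are labelled by the radius
\[
R \ = \ \lim R_* \, (m\Lambda^6)^{-1/7} ,
\]
where $R_*$ is explicit. If $0<R<\infty$, all real-time correlation functions of the radiation field converge to those of the quantized Maxwell field in the presence of a perfectly diamagnetic ball of radius $R$, which scatters photons. If $R=0$, the limit is the free field. If $R=\infty$, the electron cannot be localized. The result holds for a spinless point charge in three dimensions, at any coupling, without dipole approximation, product ansatz, or infrared cutoff.
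\end{abstract}

\section{Introduction and Result}

Pauli and Fierz introduced their model of a nonrelativistic charge interacting with photons in 1938 \cite{PF}. At fixed ultraviolet cutoff it has a well developed mathematical theory, see \cite{Spohn}. For a particle coupled linearly to a scalar field, Nelson removed the cutoff in 1964 \cite{Nelson}. For a point charge minimally coupled to the radiation field, we know of such a construction only in the dipole approximation \cite{BNP}. The corresponding problem for the full model is the motivation of the work of Bach and Hach \cite{BH}, and it is the subject of this paper.

We study the Hamiltonian
\begin{align} \label{H}
H_{m,\Lambda} \ = \ \frac{1}{2m}\big(-i\nabla_x-\sqrt{\alpha}\,A(x)\big)^2+H_\ph
\end{align}
of a spinless electron of bare mass $m>0$. Here $A$ is the vector potential in Coulomb gauge, restricted to momenta $|k|\le\Lambda$, and $H_\ph$ is the field energy, see Section~\ref{sec-2}. The coupling $\alpha>0$ is arbitrary and fixed. We write $E_\gs:=\inf\spec H_{m,\Lambda}$ and $\hH:=H_{m,\Lambda}-E_\gs$.

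For $m=1$, Lieb and Loss \cite{LL1} proved that $c\Lambda^{3/2}\le E_\gs\le C\Lambda^{12/7}$. Bach and Hach \cite{BH} reduced the asymptotics of the energy of product states to the minimization of
\begin{align} \label{Nash}
\cF_\beta(\phi) \ := \ \tfrac12\|\nabla\phi\|_2^2+\beta\|\phi\|_1
\end{align}
under the constraint $\|\phi\|_2=1$. Futakuchi \cite{Fu1} recently showed that this functional also gives the leading term of $E_\gs$. In \cite{Fu2} he proved that the effective mass is at least $m(\Lambda/m)^{8/7-\eps}$ for large $\Lambda/m$. Mass renormalization in the sense of \cite{HS} is therefore impossible, as anticipated in \cite{LL2}.

These results concern the bottom of the energy-momentum spectrum. They do not tell whether the radiation field and its dynamics converge as $\Lambda\to\infty$, or whether any interaction survives. We answer both questions for every choice of $m=m(\Lambda)$.

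We first describe the limit. Let $\fh$ be the real Hilbert space of square-integrable, divergence-free vector fields on $\RR^3$. For $0\le R<\infty$ and the open ball $B_R=B(0,R)$, set
\begin{align}
\fh_R \ := \ \big\{a\in\fh \ \big| \ \curl a=0 \text{ in } B_R\big\} .
\end{align}
Let $P_R$ be the orthogonal projection of $L^2$ onto $\fh_R$, and let $\Omega_R^2$ be the operator on $\fh_R$ defined by the form $\|\nabla a\|_2^2$ on $\fh_R\cap H^1$. The Bose field with one-particle Hamiltonian $\Omega_R$ is the Maxwell field from which a ball expels all magnetic flux. For $R=0$ it is the free field. Given $t_1,\dots,t_k\in\RR$ and $f_1,\dots,f_k\in C_0^\infty(\RR^3;\RR^3)$, its vacuum correlation function is
\begin{align} \label{WR}
\cW_R \ := \ \exp\Big(-\frac14\sum_j\la f_j,\Omega_R^{-1}P_Rf_j\ra
-\frac12\sum_{j<l}\la f_j,\Omega_R^{-1}e^{-i(t_j-t_l)\Omega_R}P_Rf_l\ra\Big) .
\end{align}
We write $\cW_{R,z}$ if the ball is centered at $z$. The corresponding observable of the Pauli-Fierz model is
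\begin{align} \label{O}
\cO \ := \ \big(e^{it_1\hH}e^{iA(f_1)}e^{-it_1\hH}\big)\cdots\big(e^{it_k\hH}e^{iA(f_k)}e^{-it_k\hH}\big) .
\end{align}
Let $\xi\approx4.4934$ be the first positive solution of $\tan\xi=\xi$, let $j_0(t):=t^{-1}\sin t$, and set
\begin{align} \label{Rstar}
R_* \ := \ \Big(\frac{54\,\pi^3\,\xi^4}{5\,\alpha}\Big)^{1/7} .
\end{align}
We denote by $\rho_R$ the probability measure on $B_R$ with density proportional to $[j_0(\xi|x|/R)-j_0(\xi)]^2$, and put $\rho_0:=\delta_0$.

Given sequences $\Lambda_n\to\infty$ and $m_n>0$, a \emph{vacuum sequence} is a sequence of unit vectors $\Phi_n$ with $\la\Phi_n,\hH\Phi_n\ra\to0$. We call a sequence of vectors \emph{centered} if $\|\one[|x|>R+\delta]\Phi_n\|\to0$ for all $\delta>0$, with $R$ as in the following theorem, which is our main result.

\begin{theorem} \label{main}
Let $\alpha>0$, $m_n>0$, and $\Lambda_n\to\infty$, and suppose that $R_*(m_n\Lambda_n^6)^{-1/7}\to R\in[0,\infty]$. If $R<\infty$, the following hold true.
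\begin{itemize}
\item[(i)] Centered vacuum sequences exist.
\item[(ii)] For every centered vacuum sequence, the distribution of $x$ converges weakly to $\rho_R$ and, for all $k$, $t_j$, and $f_j$,
\begin{align} \label{mainlim}
\lim_{n\to\infty}\la\Phi_n,\cO\,\Phi_n\ra \ = \ \cW_R .
\end{align}
\item[(iii)] For every vacuum sequence in which the distribution of $x$ is tight, there are a subsequence and a probability measure $\nu$ on $\RR^3$ such that this distribution converges to $\rho_R*\nu$ and $\la\Phi_n,\cO\,\Phi_n\ra\to\int\cW_{R,z}\,d\nu(z)$, for all $k$, $t_j$, and $f_j$.
\end{itemize}
If $R=\infty$, the distribution of $x$ is not tight in any vacuum sequence.
\end{theorem}

The theorem identifies the renormalized Hamiltonian as $\mathrm{d}\Gamma(\Omega_R)$. Indeed, all matrix elements of $e^{-it\hH}$ between vectors of the form $\cO\Phi_n$ are, up to $o(1)$, of the type \eqref{mainlim}. They converge to the matrix elements of $e^{-it\,\mathrm{d}\Gamma(\Omega_R)}$ between coherent vectors.

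For $m\sim\Lambda^{-6}$ the limit differs from the free theory, also outside the ball. For example, $\Omega_R$ is reduced by the magnetic multipole fields $|x|^{-1}u(|x|)\,x\times\nabla Y_l$, where $Y_l$ is a spherical harmonic of degree $l\ge1$. Such a field lies in $\fh_R$ if and only if $u=0$ on $(0,R)$. On these fields $\Omega_R^2$ acts as $-\partial_r^2+l(l+1)r^{-2}$ with a Dirichlet condition at $R$, so that photons are scattered with the phase shifts of a hard sphere. The picture resembles Casimir's model of the electron as a conducting shell \cite{Casimir}. Our ball is not a conductor, however, since curl-free fields penetrate it. The limiting field is quasifree, and the ball does not recoil, in agreement with \cite{Fu2}. We obtain no rate of convergence, and our method does not cover spin.

The proof has five steps.
\begin{itemize}
\item[(1)] We diagonalize the electric field. In this representation the semigroup preserves positivity, as Hiroshima found \cite{Hi}. Consequently $\hH$ controls the gradient of the phase of any wave function. In Section~\ref{sec-2} we deduce bounds on $A(f)$ that are uniform in $m$ and $\Lambda$, and we scale the model to $\Lambda=L$, $m=L^{-6}$.

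\item[(2)] In Sections~\ref{sec-3} and \ref{sec-4} we show that the electron density and the electric energy density of a state of low energy are determined by the minimizer of \eqref{Nash}, which is supported in a ball. We use the commutator estimate of \cite{LL1} with a weight adapted to the state. This gives, in passing, another proof of the energy asymptotics of \cite{Fu1} at fixed $\alpha$.

\item[(3)] Since $1/m=L^6$, an electron tail of probability $L^{-6}$ outside the ball would already give the photons a mass there. In Section~\ref{sec-5} we bound this probability by $CL^{-8}$, and we construct an almost conserved observable for the center of the ball. A position estimator built from a low level set of the photon cloud, controlled by an Agmon estimate, was used in \cite{Fu2}. Ours is an analogue in the electric representation.

\item[(4)] In Section~\ref{sec-6} we prove a Meissner effect. The magnetic flux through a small loop changes the phase of the wave function by the same amount as moving the electron around this loop, and by (1) the latter change is tiny.

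\item[(5)] In Section~\ref{sec-7} we use (3) and (4) to close a Schwinger-Dyson equation for the Euclidean generating functional. We solve it and continue to real times.
\end{itemize}

\section{The Model in the Electric Representation} \label{sec-2}

Let $P_C$ be the projection onto $\fh$, $\omega:=|k|$, $Q:=\one[|k|\le\Lambda]P_C$, and $\|f\|_{-1}:=\|\omega^{-1}f\|_2$. On the Fock space $\mathfrak F$ over the complexification of $Q\fh$ we define, for real $f\in L^2\cap\dot H^{-1}$,
\begin{align*}
A(f) \ &:= \ 2^{-1/2}\big[\mathsf a^*(\omega^{-1/2}Qf)+\mathsf a(\omega^{-1/2}Qf)\big] , \\
\Pi(f) \ &:= \ i\,2^{-1/2}\big[\mathsf a^*(\omega^{1/2}Qf)-\mathsf a(\omega^{1/2}Qf)\big] ,
\end{align*}
so that $[A(f),\Pi(g)]=i\la f,Qg\ra$. We set $H_\ph:=\mathrm d\Gamma(\omega)$, $A_\mu(x):=A(\varphi_{x,\mu})$ with $\varphi_{x,\mu}:=Q(\delta_xe_\mu)$, and $D:=\nabla_x-i\sqrt\alpha A(x)$. The operator $\hH$ on $L^2(\RR^3)\otimes\mathfrak F$ is defined by the closed form
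\begin{align}
q(\Phi) \ := \ \frac1{2m}\|D\Phi\|^2+\|H_\ph^{1/2}\Phi\|^2-E_\gs\|\Phi\|^2 \ \ge \ 0
\end{align}
on the form domain $\cQ$ of $-\Delta+H_\ph$. We write $\|\Phi\|_+^2:=q(\Phi)+\|\Phi\|^2$ and $\la M\ra_\Phi:=\la\Phi,M\Phi\ra$. The density $\rho(x)=\|\Phi(x)\|^2$ obeys the diamagnetic inequality $\|\nabla\sqrt\rho\|_2\le\|D\Phi\|$.

We realize $\mathfrak F$ as the Gaussian $L^2$-space in which all $\Pi(f)$ are multiplication operators. Let $\partial_f=\la Qf,\nabla_\Pi\ra$ be the derivative in the direction $Qf$. Then
\begin{align} \label{rep}
-iA(f) \ = \ \partial_f-\Pi(\omega^{-1}f) , \qquad
\|H_\ph^{1/2}\Phi\|^2 \ = \ \tfrac12\|\omega\nabla_\Pi\Phi\|^2 .
\end{align}
Thus $e^{iA(f)}$ is a translation of $\Pi$ by $Qf$, followed by multiplication by a positive function. Moreover, $D_\mu$ is a real first-order operator with principal part
\[
\sd_\mu \ := \ \partial_{x_\mu}+\sqrt\alpha\,\partial_{\varphi_{x,\mu}} .
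\]
We use the usual chain rules for Lipschitz functions on Gaussian spaces \cite{BoH}, and we regard $|\Phi|^2$ as a measure on the configurations $(x,\Pi)$. For a real Lipschitz function $\zeta(x,\Pi)$ let
\[
\Gamma(\zeta) \ := \ \frac1{2m}|\sd\zeta|^2+\frac12\|\omega\nabla_\Pi\zeta\|_2^2 ,
\]
summed over the components if $\zeta$ is vector-valued. If $\zeta$ and $\Gamma(\zeta)$ are bounded, the IMS formula reads
\begin{align} \label{IMS}
q(\zeta\Phi) \ = \ \rRe q(\zeta^2\Phi,\Phi)+\la\Gamma(\zeta)\ra_\Phi .
\end{align}
Next, let $J:=\rIm(\overline\Phi D\Phi)/|\Phi|$ and $J_\ph:=\rIm(\overline\Phi\,\omega\nabla_\Pi\Phi)/|\Phi|$, both zero where $\Phi=0$. Since $D$ is real,
\begin{align} \label{phase}
q(\Phi) \ = \ q(|\Phi|)+\frac1{2m}\|J\|^2+\frac12\|J_\ph\|^2 , \qquad q(|\Phi|)\ge0 .
\end{align}

\begin{lemma} \label{lem-unif}
For all $m,\Lambda>0$ and $u,v\in\cQ$, with a universal constant $C$,
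\begin{align}
\label{A1} |\la v,A(f)u\ra| \ &\le \ 2^{-1/2}\|f\|_{-1}\big(\|v\|\,q(u)^{1/2}+\|u\|\,q(v)^{1/2}\big) , \\
\label{A2} q(e^{iA(f)}u) \ &\le \ 2q(u)+\|f\|_2^2\|u\|^2 , \\
\label{A3} \|A(f)u\|^2 \ &\le \ C\|f\|_{-1}^2\,q(u)+C\|f\|_{-1}\|f\|_2\|u\|^2 , \\
\label{A4} |\rIm q(\zeta u,u)| \ &\le \ \la\Gamma(\zeta)\ra_u^{1/2}\,q(u)^{1/2} .
\end{align}
\end{lemma}
\begin{proof}
By \eqref{rep}, $\la A(f)\ra_u=-\int|u|\,\la\omega^{-1}Qf,J_\ph\ra$, so \eqref{phase} gives \eqref{A1} for $u=v$. Hence $\pm A(f)\le\|f\|_{-1}(\lambda\hH+\frac1{2\lambda})$ for all $\lambda>0$. Optimizing the resulting bound on $\la v,A(f)u\ra$ over $\lambda$ gives \eqref{A1} in general. Estimate \eqref{A2} follows from
\[
q(e^{iA(f)}u)+q(e^{-iA(f)}u) \ = \ 2q(u)+\|Qf\|_2^2\|u\|^2 .
\]
For \eqref{A3}, take $\chi\in C_0^\infty(-1,1)$ with $\sum_{j\in\ZZ}\chi(\cdot-j)^2=1$, and set $u_j:=\chi(A(f)/\lambda-j)u$. These cutoffs commute with $D$, and the IMS formula in the variable $A(f)$ gives $\sum_jq(u_j)\le q(u)+C\lambda^{-2}\|f\|_2^2\|u\|^2$. By \eqref{A1}, $(|j|-1)_+^2\lambda^2\|u_j\|^2\le2\|f\|_{-1}^2q(u_j)$. We sum over $j$ and choose $\lambda^2=\|f\|_{-1}\|f\|_2$. Finally, \eqref{A4} follows from \eqref{phase} and the Cauchy-Schwarz inequality.
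\end{proof}

A dilation by the length $\ell$ gives the unitary equivalence
\begin{align} \label{scale}
H_{m,\Lambda} \ \cong \ \ell^{-1}H_{L^{-6},L} , \qquad
\ell:=(m\Lambda^6)^{-1/7} , \quad L:=\Lambda\ell=(\Lambda/m)^{1/7} .
\end{align}
\emph{In Sections~\ref{sec-3}--\ref{sec-6} we take $m=L^{-6}$ and $\Lambda=L$, with $L$ large.} There we use
\begin{align}
K \ := \ \tfrac12D^*D+L^{-6}H_\ph , \qquad E_L \ := \ \inf\spec K , \qquad \hH \ = \ L^6(K-E_L) .
\end{align}
The localization error for $K$ is $\Gamma_K:=L^{-6}\Gamma$. Constants may depend on $\alpha$.

\section{The Auxiliary Functional and the Upper Bound} \label{sec-3}

We set $\beta:=\sqrt\alpha/(6\pi^2)$, as in \cite{Fu1}, and denote by $F_*$ the infimum of $\cF_\beta$ over normalized functions. By scaling, $F_*$ is proportional to $\beta^{4/7}$, and
\begin{align} \label{hom}
\cF_\beta(u) \ \ge \ F_*\,\|u\|_2^{10/7} \qquad\text{for all } u\in H^1\cap L^1 .
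\end{align}
Optimizing over dilations shows that minimizers are optimizers of Nash's inequality. By the theorem of Carlen and Loss \cite{CL}, see also \cite[Thm.~1.1]{BDS}, these are exactly the translates, dilates, and multiples of $[j_0(\xi|x|)-j_0(\xi)]\one[|x|<1]$. The Euler-Lagrange equation and the normalization fix the parameters. The nonnegative minimizers are thus the translates $\phi_z:=\phi_*(\cdot-z)$ of
\begin{align}
\phi_*(x) \ = \ \frac{\beta R_*^2}{\xi^2}\Big(1-\frac{j_0(\xi|x|/R_*)}{j_0(\xi)}\Big)\one[|x|<R_*] ,
\qquad R_*^7=\frac{3\xi^4}{10\pi\beta^2} ,
\end{align}
in accordance with \eqref{Rstar}.

\begin{lemma} \label{lem-Nash}
For every $0<\delta\le1$ there are $\eps_0,C>0$ with the following property. If $\phi\ge0$, $\|\phi\|_2=1$, and $\cF_\beta(\phi)\le F_*+\eps$ with $0<\eps\le\eps_0$, then for some $z\in\RR^3$
\[
\|\phi-\phi_z\|_1+\|\phi-\phi_z\|_2 \ \le \ \delta , \qquad \int_{|y-z|>R_*+\delta}\phi \ \le \ C\eps .
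\]
\end{lemma}
\begin{proof}
A minimizing sequence is bounded in $H^1\cap L^1$, and its $L^4$-norms are bounded below. After translations, a subsequence converges weakly and almost everywhere to a function of mass $a>0$ \cite{Lieb}. The Brezis-Lieb lemma \cite{BL} and \eqref{hom} give $1\ge a^{5/7}+(1-a)^{5/7}$. Hence $a=1$, and the convergence is strong in $H^1\cap L^1$. So $\|\phi-\phi_z\|_1+\|\phi-\phi_z\|_2$ is as small as we wish if $\eps_0$ is small.

Let $z=0$, $r_k:=R_*+\delta(1-2^{-k})$, and $p_k:=\int_{|y|>r_k}\phi^2$. Let $\chi_k$ be a smooth cutoff that rises from $0$ at $|y|=r_k$ to $1$ at $|y|=r_{k+1}$. The identity $\|\nabla(\chi\phi)\|_2^2=\int\chi^2|\nabla\phi|^2-\int\chi\Delta\chi\,\phi^2$ gives
\[
\cF_\beta(\chi_k\phi)+\cF_\beta((1-\chi_k)\phi) \ \le \ \cF_\beta(\phi)+C4^kp_k .
\]
By \eqref{hom}, the second term is at least $F_*(1-p_k)$, and therefore
\[
F_*\,p_{k+1}^{5/7} \ \le \ \cF_\beta(\chi_k\phi) \ \le \ \eps+C4^kp_k .
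\]
As long as $4^kp_k>\eps$, we have $p_{k+1}\le(C4^kp_k)^{7/5}$. Since $p_0$ is small, induction yields $p_k\le2^{-7k}p_0$ in this range. Hence $4^kp_k\le\eps$ for some $k$, and then $\beta\|\chi_k\phi\|_1\le C\eps$.
\end{proof}

The following bound is contained in \cite{Fu1}. We include a short proof.

\begin{lemma} \label{lem-up}
$E_L\le F_*+CL^{-1/2}$.
\end{lemma}
\begin{proof}
The ground state energy of $H_\ph+\frac12\int V(y)^2A(y)^2\,dy$ is at most $\frac12\mathrm{Tr}(QV^2Q)^{1/2}$, see \cite[Sect.~2]{LL1} or \cite[Sects.~4, 6]{BH}. Product states with real normalized $\phi$ thus give
\[
E_L \ \le \ \tfrac12\|\nabla\phi\|_2^2+\tfrac12\sqrt\alpha\,L^{-3}\|\phi\,Q\|_{\mathrm{tr}} .
\]
The function $\sqrt{\phi_*}$ is Lipschitz, and its gradient has bounded variation. Smoothing it, we obtain a real $g$ with Fourier support in $B_L$, $\|g\|_4=1$, and $\cF_\beta(g^2)\le F_*+CL^{-1/2}$, which is bounded in $H^1$. The symbol of $Q$ obeys $\int\tr[(1-Q(k+p))Q(k)]\,dk\le CL^2|p|$ for $|p|\le L$, so $\|(1-Q)gQ\|_{\mathrm{HS}}\le CL$. Hence
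\begin{align*}
\|g^2Q\|_{\mathrm{tr}} \ &\le \ \|gQ\|_{\mathrm{HS}}^2+\big\|g\,\one[|k|\le2L]\big\|_{\mathrm{HS}}\,\|(1-Q)gQ\|_{\mathrm{HS}} \\
&\le \ \frac{L^3}{3\pi^2}\|g^2\|_1+CL^{5/2} ,
\end{align*}
and we choose $\phi=g^2$.
\end{proof}

\section{Lower Bound and Profile of the Electric Field} \label{sec-4}

We use the parameters
\begin{align}
\theta \ := \ L^{-\kappa} , \qquad r \ := \ \theta^{40} , \qquad s \ := \ L^{-1/4} .
\end{align}
In a bound of the form $\theta^{-p}$, the exponent $p$ does not depend on $\kappa$. We write $\fn$ for any quantity that is $O(\theta^{-p}s)$. Only finitely many such exponents occur, and we fix $\kappa>0$ so small that always $\fn=O(\theta^2)$.

\subsection{Local Fields and Frozen States}

Let $S:=\chi(|k|/L)P_C$, where $0\le\chi\le1$ is supported in $(\theta,1)$, equals $1$ on $[2\theta,1-\theta]$, and obeys $|\chi^{(j)}|\le C\theta^{-j}$. The convolution kernel of $S$ satisfies $\int S=0$, $|S|\le CL^3$ and, by Plancherel's theorem and the Cauchy-Schwarz inequality,
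\begin{align} \label{S}
\int(L|y|)^{2j}|S|^2\le C\theta^{-2j}L^3 \quad (0\le j\le3) , \qquad \int(1+L|y|)|S|\le C\theta^{-3} .
\end{align}
Since $S$ is a contraction on $L^2$, commuting it with a function $g$ gives
\begin{align} \label{comm}
\|g\,Sv\|_2 \ \le \ \|gv\|_2+C\theta^{-3}L^{-1}\|\nabla g\|_2\|v\|_\infty .
\end{align}
The rescaled electric field $\cE:=L^{-3}S\Pi$ responds to the motion of the electron according to
\begin{align} \label{resp}
\partial_{\varphi_{x,\mu}}\cE(y) \ = \ L^{-3}S(y-x)e_\mu .
\end{align}
If $\zeta(\cE)$ has Lipschitz constant $M$ with respect to the $L^2$-norm of $\cE$, it follows that
\begin{align} \label{slow}
\Gamma_K(\zeta) \ \le \ CM^2L^{-3} .
\end{align}
We truncate $\cE$ by means of $T(v):=v(1+\theta^{20}|v|^2)^{-1/2}$, and define
\begin{align}
\tau \ &:= \ |T(\cE)|^2 , \qquad \Sigma \ := \ \eta_r*\tau , \qquad W \ := \ S\,T(\cE) , \\ \nonumber
N(y) \ &:= \ \sqrt\alpha\,L^{-3}\int\tr\big[S(y-y')\,T'(\cE(y'))\,S(y'-y)\big]\,dy' .
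\end{align}
Here $\eta_\lambda(y)=\lambda^{-3}\eta(y/\lambda)$, and $\eta$ is a radial probability density with $\sqrt\eta\in C_0^\infty(B_1)$. Note that $\tau\le\min\{|\cE|^2,\theta^{-20}\}$ and $|W|\le C\theta^{-13}$. Since $\dv W=0$ and $\|T'-1\|\le2\theta^{20}|T|^2$, we have
\begin{align} \label{N}
\sd\cdot W(x) \ = \ N(x) , \qquad N \ \ge \ 2\beta'-C\theta^{20}\,(L^{-3}|S|^2)*\tau ,
\end{align}
where $\beta':=\frac12\sqrt\alpha L^{-3}\tr(S*S)(0)=\beta+O(\theta)$.

A function $G(y)$ depending on $\cE$ is a \emph{local field} with constant $M_G$ if $|G|\le M_G$ and if $\cE\mapsto G$ has Lipschitz constant $M_G$ both in the $L^2$-norm and in the $L^\infty$-norm. The functions $\tau$, $W_\mu$, $|W|^2$, and $N$ are local fields with $M_G\le\theta^{-p}$. We call these the \emph{basic fields}.

\begin{lemma} \label{lem-av}
If $G$ is a local field, $h\in W^{1,\infty}(\RR^3)$, and $\lambda>0$, then
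\[
\big|\la h(x)\,(G-\eta_\lambda*G)(x)\ra_\Phi\big| \ \le \ C\lambda M_G\|h\|_{W^{1,\infty}}\big(\|\Phi\|^2+\|D\Phi\|^2\big) .
\]
\end{lemma}
\begin{proof}
We have $\delta_0-\eta_\lambda=\dv\gamma$ for a radial vector field with $\|\gamma\|_1\le\lambda$. Set $Y:=h(x)(\gamma*G)(x)$. By \eqref{resp} and $|S|\le CL^3$, both $Y$ and $\sd\cdot Y-h(x)(G-\eta_\lambda*G)(x)$ are bounded by $C\lambda M_G\|h\|_{W^{1,\infty}}$. The claim follows from $\la\sd\cdot Y\ra_\Phi=-2\rRe\la Y\Phi,D\Phi\ra$.
\end{proof}

We call a unit vector $\Phi\in\cQ$ \emph{frozen} in the ball $\cB=B(y_0,2/\theta)$ if it is supported in $|x-y_0|\le1/\theta$ and if, for each basic field $G$, there is a nonrandom function $\overline G$ such that
\begin{align} \label{frozen}
\sup_{\cB}|\eta_s*G-\overline G| \ \le \ CM_G\,s \qquad\text{a.e.\ on } \{\Phi\ne0\} .
\end{align}
We write $\cB':=B(y_0,2/\theta-1)$.

\begin{lemma} \label{lem-freeze}
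There is a countable partition of unity $\sum_j\zeta_j(x,\cE)^2=1$ with $\sum_j\Gamma_K(\zeta_j)\le C\theta^2$, such that every nonzero $\zeta_j\Phi$ is frozen after normalization. If $\Phi$ is frozen, with density $\rho$ and $\la K\ra\le\theta^{-1}$, then
\begin{align} \label{dec}
\la h(x)G(x)\ra \ = \ \int\rho(y)h(y)\la G(y)\ra\,dy+\fn
\end{align}
for all basic fields $G$ and all $h$ with $\|h\|_{W^{1,\infty}}\le\theta^{-p}$.
\end{lemma}
\begin{proof}
We first localize $x$ in balls of radius $1/\theta$, at the cost $C\theta^2$. For each ball we take a grid of mesh $s^2$ in $\cB$, and we localize the values of $\eta_s*G$ at its $C\theta^{-3}s^{-6}$ points in intervals of length $s$. By \eqref{slow}, each value costs $\theta^{-p}s^{-5}L^{-3}$. The total is $\theta^{-p}s^{-11}L^{-3}=\fn$. As $|\nabla\eta_s*G|\le CM_G/s$, we obtain \eqref{frozen}.

To prove \eqref{dec}, we replace $G$ by $\eta_s*G$ using Lemma~\ref{lem-av}, and then by $\eta_s*\la G\ra$ using \eqref{frozen}. The convolution is removed by means of $\|\nabla(\rho h)\|_1\le\theta^{-p}$.
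\end{proof}

We call the normalized vectors $\Phi_j=\zeta_j\Phi/\|\zeta_j\Phi\|$ the \emph{components} of $\Phi$, and $p_j=\|\zeta_j\Phi\|^2$ their weights. Then $|\Phi|^2=\sum_jp_j|\Phi_j|^2$, and \eqref{IMS} gives
\begin{align} \label{comp}
\sum_jp_j\la K-E_L\ra_{\Phi_j} \ \le \ \la K-E_L\ra_\Phi+C\theta^2\|\Phi\|^2 .
\end{align}

\subsection{The Energy of a Frozen State}

For a frozen state with density $\rho$ we set $t(y):=\la\tau(y)\ra$ and $\phi:=(\gamma*\rho)^{1/2}$, where $\gamma$ is now the probability density proportional to $\exp(-\sqrt{1+|y/r|^2})$. Then $\|\phi\|_2=1$ and $|\nabla^j\phi|\le C_jr^{-j}\phi$, and $\phi$ decays exponentially on the scale $r$ away from the support of $\rho$.

\begin{theorem} \label{thm-low}
Let $\Phi$ be frozen in $\cB$, with $\la K\ra\le\theta^{-1}$. Let $0\le g\le\theta^{-1}$ be a function whose first two derivatives are bounded by $\theta^{-100}$. Then
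\begin{align}
\label{low1} L^{-6}\la H_\ph\ra \ &\ge \ \frac12\int_\cB t-C\theta , \\
\label{low2} \frac12\|D\Phi\|^2 \ &\ge \ \frac12\|\nabla\phi\|_2^2+\beta'\int g\,\phi-\frac12\int_\cB g^2\,t-C\theta .
\end{align}
\end{theorem}
\begin{proof}
Integrating $\Pi(f)^2\le2\mathsf a^*(\omega^{1/2}f)\mathsf a(\omega^{1/2}f)+\|\omega^{1/2}f\|_2^2$ over $f=S\delta_ye_\mu$ gives $\frac12\int_\cB|S\Pi|^2\le H_\ph+CL^4|\cB|$. This proves \eqref{low1}.

Let $\chi_0$ be a smooth cutoff that is supported in $\cB$ and equals $1$ on $B(y_0,1/\theta+1)$. We set
\[
b:=\frac{g\,\chi_0}{\phi+\theta^5}\le\theta^{-6} , \qquad Z:=-\gamma*\nabla\log\phi , \qquad Y:=b(x)W(x)+Z(x) .
\]
From $\|(D+Y)\Phi\|^2\ge0$ and \eqref{N} we obtain
\begin{align} \label{square}
\|D\Phi\|^2 \ \ge \ \la\dv Z-|Z|^2\ra+\la h\cdot W\ra+\la bN\ra-\la b^2|W|^2\ra ,
\end{align}
where $h:=\nabla b-2bZ$ and all functions are evaluated at $x$. By Jensen's inequality, the first term is at least
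\[
\int\phi^2\big(-\Delta\log\phi-|\nabla\log\phi|^2\big) \ = \ \|\nabla\phi\|_2^2 .
\]
To the other terms we apply \eqref{dec}. The second becomes $\int S(\rho h)\cdot\la T(\cE)\ra+\fn$. This is $\fn$, because $\int S=0$ implies $\|S(\rho h)\|_1\le C\theta^{-3}L^{-1}\|\nabla(\rho h)\|_1$.

The Gagliardo-Nirenberg inequality gives $\|\rho\|_2\le C\theta^{-3/4}$, and \eqref{low1} gives $\|t\|_{L^2(\cB)}\le C\theta^{-21/2}$. By \eqref{N} and \eqref{S}, the third term is therefore at least
\[
2\beta'\int\rho\,b-C\theta^{14}\|\rho\|_2\|t\|_{L^2(\cB)}-\fn \ \ge \ 2\beta'\int\rho\,b-C\theta .
\]
Since $\|\rho-\phi^2\|_1\le Cr\theta^{-1/2}$ and $b+b^2|W|^2\le C\theta^{-38}$, we may now replace $\rho$ by $\phi^2$ in the last two terms, with an error $C\theta$. Finally,
\[
\int\phi^2b\ge\int g\chi_0(\phi-\theta^5)\ge\int g\phi-C\theta , \qquad
\int\phi^2b^2\la|W|^2\ra\le\int_\cB g^2t+\fn ,
\]
where the second estimate uses $\phi b\le g\chi_0$ and \eqref{comm}.
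\end{proof}

\begin{corollary} \label{cor-prof}
We have $|E_L-F_*|\le C\theta$. If $\Phi$ is frozen in $\cB$ and $\la K\ra\le E_L+\eps$, with $\theta\le\eps\le1$, then $\cF_\beta(\phi)\le F_*+C\eps$ and, almost everywhere on $\{\Phi\ne0\}$,
\begin{align} \label{prof}
\sup_{\cB'}|\Sigma-\eta_r*t| \ \le \ \fn , \qquad \int_{\cB'}|\Sigma-\beta\phi| \ \le \ C\sqrt\eps .
\end{align}
\end{corollary}
\begin{proof}
Adding \eqref{low1} and \eqref{low2} with $g=1$ gives $\la K\ra\ge(1-C\theta)\cF_\beta(\phi)-C\theta$. Together with \eqref{comp} and Lemma~\ref{lem-up}, this proves the first two claims. The first bound in \eqref{prof} follows from \eqref{frozen} and $|\Sigma-\eta_s*\Sigma|\le\fn$.

Now take $g=1+\sqrt\eps\,\eta_r*h$, where $|h|\le\one_{\cB'}$. As $\|\phi\|_1$ and $\int_\cB t$ are bounded, we obtain $\sqrt\eps\int h\;\eta_r*(\beta\phi-t)\le C\eps$. We take the supremum over $h$ and use $\|\eta_r*\phi-\phi\|_{L^1(\cB)}\le Cr\theta^{-3/2}$.
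\end{proof}

\section{Localization Estimates} \label{sec-5}

\subsection{Confinement of the Electron to a Ball}

For $\delta>0$, let $\cG_\delta$ be the set of configurations for which there is a point $z$ with
\begin{align} \label{good}
|x-z| \ \le \ R_*+\delta , \qquad \int_{B(x,6R_*)}|\Sigma-\beta\phi_z| \ \le \ \delta .
\end{align}

\begin{theorem} \label{thm-conf}
For fixed $0<\delta\le R_*$, large $L$, and all $\Phi$ in the domain of $\hH$,
\[
\|\one[\cG_\delta^c]\,\Phi\| \ \le \ C_\delta\,L^{-4}\,\|(\hH+1)\Phi\| .
\]
\end{theorem}
\begin{proof}
We begin with an Agmon estimate. Let $\Upsilon\ge0$ be a function with $\Gamma_K(\Upsilon)\le\gamma_0$, and suppose that $K-E_L\ge\gamma_1\ge\gamma_0$ on vectors supported in $\{\Upsilon<1\}$. For $1\le j\le n$, \eqref{IMS} with $\zeta=\min\{1,(j-n\Upsilon)_+\}$ gives
\[
\big\|\one[\Upsilon\le\tfrac{j-1}n]\Phi\big\| \le \gamma_1^{-1}\big\|\one[\Upsilon<1](K-E_L)\Phi\big\|+n\sqrt{\gamma_0/\gamma_1}\,\big\|\one[\Upsilon<\tfrac jn]\Phi\big\| .
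\]
By iteration,
\begin{align} \label{Agmon}
\|\one[\Upsilon=0]\Phi\| \le \frac{C_n}{\gamma_1}\big\|\one[\Upsilon<1](K-E_L)\Phi\big\|+C_n\Big(\frac{\gamma_0}{\gamma_1}\Big)^{n/2}\big\|\one[\Upsilon<1]\Phi\big\| .
\end{align}

Set $\delta':=\delta/10$. For $y\in\delta'\ZZ^3$ let $U_y:=B(y,7R_*)$ and
\begin{align*}
\Delta_y \ &:= \ \inf_{z\in\RR^3}\Big\{\delta^{-1}\int_{U_y}|\Sigma-\beta\phi_z|+\theta^{-1/4}\int_{U_y\setminus B(z,R_*+\delta')}\Sigma\Big\} , \\
I_y \ &:= \ \theta^{-1/4}\int_{B(y,4\delta')}\tau .
\end{align*}
Suppose that $|x-y|\le\delta'$, $\Delta_y<1$, and $I_y>1$, and pick $z$ for which the bracket is less than $1$. Since $\int_{B(y,5\delta')}\Sigma\ge\int_{B(y,4\delta')}\tau$, the ball $B(y,5\delta')$ meets $B(z,R_*+\delta')$, and \eqref{good} follows. Hence $\cG_\delta^c$ is covered by the zero sets of the functions
\begin{align*}
\Upsilon_y \ &:= \ 2(1-\Delta_y)_++4\theta\,(|x-y|-\delta')_+ , \\
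\Upsilon_y' \ &:= \ (I_y-1)_++(|x-y|/\delta'-1)_+ .
\end{align*}

By \eqref{slow}, $\Gamma_K(\Upsilon_y)\le C\theta^2$. Consider a frozen state supported in $\{\Upsilon_y<1\}$. Then $U_y\subseteq\cB'$, and $\Delta_y>\frac12$ on its support. If its energy were at most $E_L+2\theta$, then Corollary~\ref{cor-prof} and Lemma~\ref{lem-Nash}, applied with a sufficiently small parameter, would give $\Delta_y\le\frac14+C\theta^{1/4}$. This is a contradiction. By \eqref{comp} we may thus take $\gamma_1=\theta$.

Next, $\Gamma_K(\Upsilon_y')\le C$. For a frozen state supported in $\{\Upsilon_y'<1\}$, with energy at most $\theta^{-1}$, we apply \eqref{low2} with $g=\theta^{-1/8}\chi$. Here $\chi$ is a cutoff that equals $1$ on $B(y,3\delta')$ and is supported in $B(y,4\delta')$. Since $\int g^2t\le2$ and $\rho$ is supported in $B(y,2\delta')$, we get
\[
\la K\ra \ \ge \ \tfrac12\|\nabla\phi\|_2^2+\beta'\theta^{-1/8}\|\phi\|_1-C \ \ge \ c\,\theta^{-1/14} .
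\]
So in this case we may take $\gamma_1=c'\theta^{-1/14}$.

Each configuration lies in at most $C\theta^{-3}$ of the sets $\{\Upsilon_y<1\}$ and $\{\Upsilon'_y<1\}$. Summing the squares of \eqref{Agmon}, we arrive at
\[
\|\one[\cG_\delta^c]\Phi\| \ \le \ C\theta^{-3/2}\big(\theta^{-1}L^{-6}\|\hH\Phi\|+\theta^{n/28}\|\Phi\|\big) ,
\]
and we choose $n$ large.
\end{proof}

\subsection{The Center of the Ball}

\begin{theorem} \label{thm-center}
There are Lipschitz functions $\Xi=\Xi_L(x,\cE)\in\RR^3$ and numbers $\eps_L\to0$ such that $|\Xi-x|\le4R_*$, $\|\omega\nabla_\Pi\Xi\|_2\le\eps_L$, and the following hold true.
\begin{itemize}
\item[(a)] If $\|\Phi\|\le1$ and $q(\Phi)\le L^{11/2}$, then for all $V\in W^{1,\infty}(\RR^6)$
\[
\Big|\Big\la V(\Xi,x)-\int V(\Xi,\Xi+y)\,\phi_*(y)^2\,dy\Big\ra_\Phi\Big| \ \le \ \eps_L\|V\|_{W^{1,\infty}} .
\]
\item[(b)] If $\|(\hH+1)\Phi\|\le1$, then
\[
\la\Gamma(\Xi)\ra_\Phi+L^6\big\|\one[|x-\Xi|>R_*+\eps_L]\Phi\big\|^2 \ \le \ \eps_L .
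\]
\end{itemize}
\end{theorem}
\begin{proof}
Fix a small $d>0$ and set $\delta:=d^2$. We prove the assertions for $L\ge L(d)$, with $Cd$ in place of $\eps_L$ and $C$ independent of $d$. The theorem follows by letting $d=d_L\to0$ slowly.

Let $\Theta$ be smooth and nondecreasing, with $\Theta(0)=0$ and $\Theta=1$ on $[1,\infty)$, and let $\Theta_d:=\Theta(\cdot/d)$. Let $w$ be a smooth cutoff that equals $1$ on $B_{3R_*}$ and is supported in $B_{4R_*}$. With $c_0:=|B_{R_*/4}|/8$ we define
\[
\mu:=\big(\eta_{R_*/2}*\Theta_d(\Sigma)-\tfrac12\big)_+ , \qquad
\Xi:=x+\frac{\int(y-x)\,w(y-x)\,\mu(y)\,dy}{\max\{c_0,\int w(y-x)\,\mu(y)\,dy\}} .
\]
Then $|\Xi-x|\le4R_*$ and $|\nabla_x\Xi|\le C$. Suppose that \eqref{good} holds. On $B(x,5R_*)$, the function $\eta_{R_*/2}*\Theta_d(\Sigma)$ then differs by at most $Cd$ from $\eta_{R_*/2}*\Theta_d(\beta\phi_z)$. The latter is radial about $z$, equals $1$ on $B(z,R_*/4)$, and vanishes outside $B(z,3R_*/2)$. So the integral in the denominator exceeds $c_0$, and $\Xi$ is the barycenter of the restriction of $\mu$ to $B(z,3R_*/2)$. Consequently,
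\begin{align} \label{onG}
\nabla_x\Xi=0 \quad\text{and}\quad |\Xi-z|\le Cd \qquad\text{whenever \eqref{good} holds.}
\end{align}

\emph{(a)} Call a component of $\Phi$ good if its energy is at most $E_L+\theta^{1/2}$. By \eqref{comp}, the other components have total weight $o(1)$. For a good component, Corollary~\ref{cor-prof} and Lemma~\ref{lem-Nash} provide a nonrandom $z$ such that, uniformly,
\begin{align} \label{goodcomp}
\|\rho-\phi_z^2\|_1=o(1) , \qquad \int_{\cB'}|\Sigma-\beta\phi_z|=o(1) .
\end{align}
Hence \eqref{good} holds for this $z$ with probability $1-o(1)$, and (a) follows from \eqref{onG}.

\emph{(b)} The second term is controlled by \eqref{onG} and Theorem~\ref{thm-conf}. Under a variation $\delta\cE$ of the field, $\Xi$ changes to first order by
\[
\int\big[\eta_r*(\psi\,\Theta_d'(\Sigma))\big]\;\tau'\cdot\delta\cE \;dy , \qquad \tau':=2T'(\cE)T(\cE) .
\]
Here $|\tau'|\le2\sqrt\tau$, and $\psi$ is a function that depends on the configuration, is supported in $B(x,5R_*)$, and obeys $|\psi|+|\nabla\psi|\le C$. In particular $\|\omega\nabla_\Pi\Xi\|_2\le Cd^{-1}\theta^{-10}L^{-2}$. We insert \eqref{resp} and replace $\psi(y)$ by $\psi(x)$. By \eqref{S}, the error is $O(L^{-3}d^{-1}\theta^{-13}r)$. It follows that
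\[
\Gamma(\Xi) \le CL^6\,\one[\cG_\delta^c]+C\,G(x)+o(1) , \quad G:=|S(h\tau')|^2 , \quad h:=\eta_r*\Theta_d'(\Sigma) .
\]
The first term has expectation $o(1)$ by Theorem~\ref{thm-conf}. The function $G$ is a local field with $M_G\le C_d\,\theta^{-36}$. By Lemma~\ref{lem-av} we may therefore replace it by $\eta_r*G$. Using \eqref{comm} with $g=\eta_r(x-\cdot)^{1/2}$, and $0\le h\le C/d$, we find
\begin{align*}
(\eta_r*G)(x) \ &\le \ \frac{C}{d\,r^3}\int_{B(x,r)}h\,\tau+o(1) \\
&\le \ \frac{C}{d\,r^3}\int_{B(x,2r)}\Theta_d'(\Sigma)\,\Sigma+o(1) \ \le \ \frac{C\,\mathsf v}{d}+o(1) ,
\end{align*}
where $\mathsf v\in[0,1]$ is the volume fraction of $\{\Sigma\le d\}$ in $B(x,2r)$. In a good component, \eqref{prof} shows that $\{\Sigma\le d\}\cap\cB'$ lies in the nonrandom set $\mathcal M:=\{\eta_r*t\le2d\}\cap\cB'$. By \eqref{goodcomp}, $\mathcal M\cap\{\beta\phi_z\ge3d\}$ has measure $o(1)$, and
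\[
\la\mathsf v\ra \ \le \ \int_{\mathcal M}\phi_z^2+o(1) \ \le \ Cd^2+o(1) .
\]
Thus $\la\Gamma(\Xi)\ra_\Phi\le Cd+o(1)$.
\end{proof}

\section{Expulsion of the Magnetic Field} \label{sec-6}

\begin{theorem} \label{thm-Meissner}
Suppose that $\|\Phi_L\|_+\le1$ and that $\|\one[|x|>R_*+\delta]\Phi_L\|\to0$ for all $\delta>0$, along a sequence $L\to\infty$. Then $\la A(\curl g)\ra_{\Phi_L}\to0$ for all $g\in C_0^\infty(B_{R_*};\RR^3)$.
\end{theorem}
\begin{proof}
We may assume that $g=g_0e_3$, and we denote the support of $g_0$ by $\mathcal K$. Set $\sigma:=L^{-5/2}$. Let $\square_y=y+\square_0$ be a horizontal square of area $\sigma$ with a corner at $y$, and let $\upsilon_y$ be its normalized area measure. The mean magnetic field on this square is
\[
\sB_y \ := \ \sigma^{-1}\oint_{\partial\square_y}A \ = \ A(f_y) , \qquad f_y:=Q\curl(\upsilon_ye_3) .
\]
Since $\upsilon_0*g_0\to g_0$ in $L^2$, it suffices by \eqref{A1} to prove that
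\begin{align} \label{Mgoal}
\int_{\mathcal K}|\la\sB_y\ra_\Phi|\,dy \ \to \ 0 .
\end{align}
Let $u_\lambda:=e^{-i\sqrt\alpha\lambda\sB_y}\Phi$ and $v:=u_\sigma$. Let $j_y$ be the $L^2$-norm of the function $\la\omega^{-1}f_y,J_\ph\ra$. We have $\|f_y\|_{-1}\le CL^{3/2}$ and $\|f_y\|_2\le CL^{5/2}$. Moreover, $h\mapsto\la\omega^{-1}f_y,h\ra$, with values regarded as functions of $y$, is a Fourier multiplier of norm at most $1$. So \eqref{phase}, \eqref{A2}, and \eqref{A3} yield
\begin{align} \label{Mb}
\|J\|\le CL^{-3} , \qquad \int j_y^2\,dy\le2 , \qquad q(v)\le C , \qquad \|\sB_y\Phi\|\le CL^2 .
\end{align}
Let $\vartheta\in[0,\pi]$ be the angle between the complex numbers $\Phi$ and $v$. We introduce the trial function
\[
\Psi_y \ := \ M\,\sin\big(\min\{\tfrac\pi2,\vartheta/\sigma\}\big) , \qquad M:=\min\{|\Phi|,|v|\} .
\]

\emph{Step 1: $\Psi_y$ is spread over the whole ball.}
By locality,
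\[
q(M)+q(\max\{|\Phi|,|v|\}) \ = \ q(|\Phi|)+q(|v|) \ \le \ C .
\]
The function $\Psi_y$ is the imaginary part of $M\exp(i\min\{\frac\pi2,\vartheta/\sigma\})$, which is a Lipschitz function of $(\Phi,v)$. The derivatives of $\vartheta$ are bounded by the sum of those of the phases of $\Phi$ and $v$. As $q$ is real and nonnegative, \eqref{phase} gives
\[
q(\Psi_y) \ \le \ q(M)+2\sigma^{-2}\big(q(\Phi)+q(v)\big) \ \le \ CL^5 .
\]
So Theorem~\ref{thm-center}(a) applies to both $\Phi$ and $\Psi_y$. Applied to $\Phi$, it shows that $\Xi\to0$ in $|\Phi|^2$-measure, because $\phi_*>0$ on $B_{R_*}$. Since $\Psi_y\le|\Phi|$, we conclude that for fixed small $\delta>0$
\begin{align} \label{M1}
\big\|\one[|x-y|\le\delta]\Psi_y\big\|^2 \ \ge \ c\,\delta^3\|\Psi_y\|^2-o(1) ,
\end{align}
uniformly in $y\in\mathcal K$, with $c>0$ independent of $\delta$.

\emph{Step 2: $\Psi_y$ is small near $x=y$.}
Fix $|z|\le\delta$. Let $\gamma$ be the path of unit speed that runs from $0$ to $z$, around $\partial\square_z$, and back to $0$. Its length is $l\le2\delta+4\sqrt\sigma$. The parallel transport
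\[
(U_\lambda\Phi)(x) \ := \ \exp\Big(-i\sqrt\alpha\int_0^\lambda A(x+\gamma)\cdot\dot\gamma\Big)\,\Phi(x+\gamma(\lambda))
\]
is unitary, and it acts as a change of variables followed by multiplication by a positive function. It obeys $\partial_\lambda U_\lambda\Phi=U_\lambda\,\dot\gamma\cdot D\Phi$. Moreover, $(U_l\Phi)(x)=v(x)$, where $v$ is formed with $y=x+z$.

For almost every configuration, $\lambda\mapsto U_\lambda\Phi$ is thus an absolutely continuous curve in $\mathbb C$ from $\Phi$ to $v$. Its length is at most $\int_0^lU_\lambda|D\Phi|\,d\lambda$, and $|U_\lambda\Phi|\,|\partial_\lambda\arg U_\lambda\Phi|\le U_\lambda|J|$. Either the length is at least $|\Phi|/2$, or $|\Phi|\,\vartheta\le2\int_0^lU_\lambda|J|\,d\lambda$. In both cases
\[
\Psi_{x+z}(x) \ \le \ 2\int_0^l\big[U_\lambda\big(|D\Phi|+\sigma^{-1}|J|\big)\big](x)\,d\lambda .
\]
By \eqref{Mb} and $\|D\Phi\|^2\le2\la K\ra\le C$, the right side has norm at most $Cl$. We square and integrate over $z$ to get $\int\|\one[|x-y|\le\delta]\Psi_y\|^2\,dy\le C\delta^5$ for large $L$. Comparing with \eqref{M1}, and letting first $L\to\infty$ and then $\delta\to0$, we obtain
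\begin{align} \label{M2}
\int_{\mathcal K}\|\Psi_y\|^2\,dy \ \to \ 0 .
\end{align}

\emph{Step 3: Proof of \eqref{Mgoal}.}
We now use the other curve from $\Phi$ to $v$, namely $\lambda\mapsto u_\lambda$. Define, pointwise,
\[
\mathcal A:=\frac1\sigma\int_0^\sigma\rIm(\overline u_\lambda\dot u_\lambda)\,d\lambda , \quad
\mathcal J:=\frac1\sigma\int_0^\sigma\frac{|\rIm(\overline u_\lambda\dot u_\lambda)|}{|u_\lambda|}\,d\lambda , \quad
\mathcal L:=\int_0^\sigma|\dot u_\lambda|\,d\lambda .
\]
Then $\int\mathcal A=-\sqrt\alpha\la\sB_y\ra_\Phi$, $\|\mathcal J\|\le\sqrt\alpha\,j_y$, and $\|\mathcal L\|\le C\sigma L^2=CL^{-1/2}$. We claim that, for all $n\ge1$,
\begin{align} \label{M3}
|\mathcal A| \ \le \ 3\mathcal L\mathcal J+4n^{-1}\mathcal J^2+4n\,|\Phi|\,\Psi_y .
\end{align}
If $\mathcal L\ge|\Phi|/2$, then $|u_\lambda|\le3\mathcal L$, and \eqref{M3} is clear. Otherwise the curve stays in the disc of radius $|\Phi|/2$ about $\Phi$. Then its argument changes by $\pm\vartheta$, we have $a:=\vartheta/\sigma\le2\mathcal J/|\Phi|$, and $\big||u_\lambda|^2-|\Phi|^2\big|\le3\mathcal L|u_\lambda|$. Hence $|\mathcal A|\le3\mathcal L\mathcal J+|\Phi|^2a$, and \eqref{M3} follows from $a\le a^2/n+n\min\{1,a\}$.

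Integrating \eqref{M3} gives
\[
\sqrt\alpha\,|\la\sB_y\ra_\Phi| \ \le \ CL^{-1/2}j_y+Cn^{-1}j_y^2+4n\|\Psi_y\| .
\]
We integrate over $y\in\mathcal K$, use \eqref{Mb} and \eqref{M2}, and let first $L\to\infty$ and then $n\to\infty$.
\end{proof}

\section{Asymptotics of the Correlation Functions} \label{sec-7}

We return to the original units and prove Theorem~\ref{main}. The index $n$ is mostly suppressed.

If $R=\infty$, then $\ell,L\to\infty$ and $m\to0$. By \eqref{scale} and Lemma~\ref{lem-up}, any vacuum sequence obeys $\|\nabla\sqrt\rho\|_2^2\le2m(E_\gs+q(\Phi))\le C\ell^{-2}+o(1)\to0$. By Sobolev's inequality, $\rho$ is not tight. From now on $R<\infty$.

\subsection{Conservation of the Center}

We say that a sequence $\Phi$ has \emph{finite energy} if $\|\Phi\|_+$ is bounded, and that it is \emph{regular} if $\|(\hH+1)\Phi\|$ is bounded. For the indices with $m\le\Lambda^{1/2}$ we have $L\to\infty$, and we let $X$ be the function $\ell\,\Xi$, transported by the dilation \eqref{scale}. The remaining indices can be infinite in number only if $R=0$. For them $m\to\infty$, and we set $X:=x$.

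The dilation turns $\Gamma(X)$ into $\ell\,\Gamma(\Xi)$. Since $\ell$ is bounded and $m^{-1}=\ell L^6$, Theorem~\ref{thm-center} shows that $\|\omega\nabla_\Pi X\|_2\to0$ uniformly, that
\begin{align} \label{X1}
\la\Gamma(X)\ra_\Phi+m^{-1}\big\|\one[|x-X|>R+\delta]\Phi\big\|^2 \ \to \ 0
\end{align}
for regular $\Phi$ and $\delta>0$, and that
\begin{align} \label{X2}
\Big\la V(X,x)-\int V(X,X+y)\,d\rho_R(y)\Big\ra_\Phi \ \to \ 0
\end{align}
for $\Phi$ of finite energy and $V\in W^{1,\infty}$. For $X=x$ these statements are trivial. By \eqref{X2}, a sequence of finite energy is centered if and only if $X\to0$ in $|\Phi|^2$-measure. This also gives the convergence of the distribution of $x$ in Theorem~\ref{main}(ii).

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Choose unit vectors with $\|\hH\Phi\|\to0$. Let $\sum_jg_j^2=1$ be a smooth partition of unity on $\RR^3$, with $g_j$ supported in $B(z_j,\eps)$ and $z_j\in\eps\ZZ^3$. By \eqref{IMS} and \eqref{X1},
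\begin{align} \label{pieces}
\sum_jq\big(g_j(X)\Phi\big) \ \le \ q(\Phi)+C\eps^{-2}\la\Gamma(X)\ra_\Phi \ \to \ 0 ,
\end{align}
provided $\eps=\eps_n\to0$ slowly. For suitable $j=j_n$, the normalized vectors $g_j(X)\Phi$ thus form a vacuum sequence. By \eqref{X2}, $|x-X|\le R+\delta$ with probability tending to $1$ in this sequence. Translating electron and field by $-z_j$ makes it centered.
\end{proof}

\begin{lemma} \label{lem-cons}
Let $\Phi$ have finite energy, let $g\in W^{1,\infty}(\RR^3)$ be real, and let $U$ be $e^{iA(f)}$ or a bounded continuous function of $\hH$. Then $U\Phi$ has finite energy and $[g(X),U]\Phi\to0$. In particular, $U\Phi$ is centered if $\Phi$ is.
\end{lemma}
\begin{proof}
For $U=e^{iA(f)}$ we use \eqref{A2} and the fact that translating $\Pi$ by $Qf$ changes $X$ by at most $\|f\|_{-1}\sup\|\omega\nabla_\Pi X\|_2$.

Let $U$ be a function of $\hH$, and let $\mathsf P_M:=\one[\hH\le M]$. By \eqref{A4} and \eqref{X1}, $\|\mathsf P_M[g(X),\hH]\mathsf P_M\|\to0$ for every $M$. By polynomial approximation, the same holds for $\mathsf P_M[g(X),U]\mathsf P_M$. By \eqref{IMS} and \eqref{X1}, $g(X)$ maps regular sequences to sequences of finite energy. So $[g(X),U]\mathsf P_M\Phi$ has finite energy, and each of its projections $\mathsf P_{M'}$ tends to zero. It therefore tends to zero. Finally, $\|(1-\mathsf P_M)\Phi\|\le CM^{-1/2}$.
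\end{proof}

\subsection{Reduction to a Confined Electron}

Given radii $R_n'\downarrow R$, let $\cQ'$ be the set of vectors in $\cQ$ that are supported in $|x|\le R_n'$. Let $\hH'\ge0$ be the operator on $L^2(B_{R'_n})\otimes\mathfrak F$ defined by the restriction of $q$ to $\cQ'$. Functions of $\hH'$ are extended by zero.

\begin{lemma} \label{lem-Dir}
Let $\Phi$ be centered and of finite energy. If $R_n'\downarrow R$ sufficiently slowly, then for all $t\in\RR$
\[
\big\|(\hH'+1)^{-1}\Phi-(\hH+1)^{-1}\Phi\big\|_+\to0 , \qquad \big\|e^{-it\hH'}\Phi-e^{-it\hH}\Phi\big\|\to0 .
\]
\end{lemma}
\begin{proof}
The sequence $u:=(\hH+1)^{-1}\Phi$ is regular and centered. Let $\zeta:=g(X)h(x)$ be a product of cutoffs, where $g$ equals $1$ near $0$ and is supported in $B_\delta$, while $h$ equals $1$ on $B_{R+3\delta}$ and is supported in $B_{R+4\delta}$. Then $(1-\zeta)u\to0$, and $\la\Gamma(\zeta)\ra_u\to0$ by \eqref{X1}. So \eqref{IMS} gives $\|(1-\zeta)u\|_+\to0$. This remains true if $\delta\to0$ slowly. As $(\hH'+1)^{-1}\Phi$ is the $\|\cdot\|_+$-orthogonal projection of $u$ onto $\cQ'$, the first claim follows.

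By a diagonal argument, we may apply it to all the sequences $(\hH+1)^{-j}\Phi$ at once. Hence $\varphi(\hH')\Phi-\varphi(\hH)\Phi\to0$ if $\varphi$ is a power of the resolvent and, by Weierstrass' theorem, if $\varphi$ is any continuous function vanishing at infinity. We apply this to $\chi(\cdot/M)$ and $e^{-it\,\cdot}\chi(\cdot/M)$, with a cutoff $\chi$, and use $\|\Phi-\chi(\hH/M)\Phi\|\le CM^{-1/2}$.
\end{proof}

Now let $\Phi$ be a centered vacuum sequence. Since $e^{-it\hH}\Phi-\Phi\to0$, the expectation of $\cO$ differs by $o(1)$ from
\begin{align} \label{Gw}
\big\la\Phi,\;e^{iA(f_1)}e^{-w_1\hH}e^{iA(f_2)}\cdots e^{-w_{k-1}\hH}e^{iA(f_k)}\Phi\big\ra
\end{align}
with $w_j=i(t_j-t_{j+1})$. By Lemmas~\ref{lem-cons} and \ref{lem-Dir}, we can choose $R_n'\downarrow R$ so that $\hH$ may be replaced by $\hH'$ in \eqref{Gw}, and $\Phi$ by the normalization of $(\hH'+1)^{-1}\Phi$. The latter is a vacuum sequence in $\cQ'$. We make both replacements.

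Every sequence in $\cQ'$ is centered. Hence Theorem~\ref{thm-Meissner} and \eqref{X2} hold uniformly on the unit ball of $\cQ'$. By polarization,
\begin{align} \label{unif}
|\la v,A(\curl g)u\ra|+\Big|\Big\la v,\Big(V(x)-\int V\,d\rho_R\Big)u\Big\ra\Big| \ \le \ o(1)\,\|u\|_+\|v\|_+
\end{align}
for all $u,v\in\cQ'$, if $g\in C_0^\infty(B_R;\RR^3)$ and $V\in W^{1,\infty}$ are fixed. Here the dependence of the dilated $g$ on $n$ is harmless by \eqref{A1}. For $R=0$ the first term is absent.

\subsection{The Euclidean Generating Functional}

Let $\mathcal X$ be the space of divergence-free fields in $L^2(\RR;\dot H^{-1})$. For a real source $t\mapsto f_t\in\fh\cap\dot H^{-1}$ that is bounded and supported in $(-T,T)$, we solve
\[
\dot u_t=-(\hH'-iA(f_t))u_t , \quad u_{-T}=\Phi , \qquad \dot v_t=(\hH'+iA(f_t))v_t , \quad v_T=\Phi .
\]
By \eqref{A3} and standard parabolic theory, the solutions exist, and $\hH'u$, $\dot u$, $\hH'v$, $\dot v$ are square-integrable in time. We have $\|u_t\|\le1$ and $\int q(u_t)\,dt\le\frac12$, and likewise for $v$. The number
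\[
Z_n(f) \ := \ \la v_t,u_t\ra
\]
does not depend on $t$, and enlarging $T$ changes it by $o(1)$. Duhamel's formula and \eqref{A1} give
\begin{align} \label{Lip}
|Z_n(f)-Z_n(f')| \ \le \ \|f-f'\|_{\mathcal X} .
\end{align}

\begin{theorem} \label{thm-Z}
For every such source, $Z_n(f)\to e^{-\mathcal C(f)/2}$, where
\[
\mathcal C(f) \ := \ \iint\Big\la f_t,\frac{e^{-|t-t'|\Omega_R}}{2\Omega_R}P_Rf_{t'}\Big\ra\,dt\,dt' \ = \ \big\la f,(-\partial_t^2+\Omega_R^2)^{-1}P_Rf\big\ra .
\]
\end{theorem}
\begin{proof}
Since $\|\Omega_R^{-1}P_Rf_t\|_2\le\|f_t\|_{-1}$, the form $\mathcal C$ is bounded on $\mathcal X$. By \eqref{Lip} it suffices to treat a dense set of sources.

\emph{Step 1: A dense set.}
Let $\mathcal D:=P_C\,C_0^\infty(\{|x|>R\};\RR^3)$. Its elements have the form $a=\tilde a-\nabla\vartheta$, where $\tilde a$ vanishes near $\{|x|\le R\}$ and $\vartheta=\Delta^{-1}\dv\tilde a\in W^{1,\infty}$. They lie in $\fh_R$, in $\dot H^{-1}$, and in all spaces $H^j$.

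The space $\mathcal D$ is dense in $\fh_R\cap H^1$. For $R=0$ this holds because points have zero capacity. For $R>0$, a dilation and a mollification allow us to assume that $a$ is smooth and equals $\nabla\psi$ near $\overline{B_R}$, with $\psi\in C_0^\infty$. Then $a=P_C(a-\nabla\psi)$, and we cut off $a-\nabla\psi$ at infinity.

We consider the sources
\begin{align} \label{special}
f \ = \ -\ddot a-\Delta a+\curl g ,
\end{align}
with $a$ and $g$ in the algebraic tensor products $C_0^\infty(\RR)\otimes\mathcal D$ and $C_0^\infty(\RR)\otimes C_0^\infty(B_R;\RR^3)$, respectively. These are dense in $\mathcal X$. Indeed, suppose that a divergence-free $b\in L^2(\RR;\dot H^1)$ annihilates them, and let $b_\nu$ be its Fourier transform in time. For almost every $\nu\ne0$ we then have $\curl b_\nu=0$ in $B_R$ and
\begin{align} \label{ann}
\nu^2\la b_\nu,a\ra+\la\nabla b_\nu,\nabla a\ra \ = \ 0 \qquad\text{for all } a\in\mathcal D .
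\end{align}
In particular, $b_\nu\in L^6$ solves $(\nu^2-\Delta)b_\nu=0$ in $|x|>R$, so it decays exponentially. Its real and imaginary parts thus lie in $\fh_R\cap H^1$, and \eqref{ann} forces $b_\nu=0$.

If $f$ is given by \eqref{special}, then $P_Rf=(-\partial_t^2+\Omega_R^2)a$ in the form sense. Hence $\mathcal C(f)=\int\la f_t,a_t\ra\,dt$.

\emph{Step 2: The Schwinger-Dyson equation.}
Let $f$ be as in \eqref{special}, with $a_t=\tilde a_t-\nabla\vartheta_t$. Let $u,v$ be the solutions for the source $\lambda f$, where $0\le\lambda\le1$. We differentiate $\la v_t,O_tu_t\ra$, where
\[
O_t \ := \ \Pi(a_t)+\sqrt\alpha\,\vartheta_t(x)-iA(\dot a_t) .
\]
The operators $\Pi(a_t)$, $\vartheta_t(x)$, and $A(\dot a_t)$ are defined on $\cQ'$, and their unitary groups preserve $\cQ'$. Their weak commutators with $\hH'$ are thus obtained by differentiating the transformed form $q$, and no boundary terms occur. We find
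\begin{align} \label{SD}
\dot O_t+[\hH'-i\lambda A(f_t),O_t] \ = \ & iA(-\ddot a_t-\Delta a_t)+\lambda\la f_t,Qa_t\ra \\ \nonumber
&+\sqrt\alpha\,\dot\vartheta_t(x)-\frac{\sqrt\alpha}{2m}(c_t\cdot D+D\cdot c_t) ,
\end{align}
where $c_t:=Qa_t+\nabla\vartheta_t=\tilde a_t-(1-Q)a_t$. The matrix element of \eqref{SD} between $v_t$ and $u_t$ has time integral zero.

For large $n$, $\tilde a_t$ vanishes on $|x|\le R_n'$, so there $|c_t|\le C_j\Lambda^{-j}$ for every $j$. Moreover, $m^{-1}\le C\Lambda^6$, and the Fock vacuum as a trial state gives $E_\gs\le C\Lambda^2/m$. Hence $m^{-1}\|Du\|\le C\Lambda^7\|u\|_+$, and the last term of \eqref{SD} contributes $o(1)$. By \eqref{unif}, the term with $\dot\vartheta$ contributes
\[
\sqrt\alpha\,Z_n(\lambda f)\iint\dot\vartheta_t\,d\rho_R\,dt+o(1) \ = \ o(1) ,
\]
and $-\ddot a-\Delta a$ may be replaced by $f$. Consequently
\[
\frac{d}{d\lambda}Z_n(\lambda f) \ = \ \int\la v_t,iA(f_t)u_t\ra\,dt \ = \ -\lambda\,\mathcal C(f)\,Z_n(\lambda f)+o(1) ,
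\]
uniformly in $\lambda$. Since $Z_n(0)\to1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
For $u\in\cQ'$, let $u_\lambda:=e^{\lambda(-\eps\hH'+iA(f_j))}u$ and $v_\lambda:=e^{i\lambda A(f_j)}u$. Then
\[
\partial_\lambda\|u_\lambda-v_\lambda\|^2 \ = \ -2\eps\rRe q(u_\lambda-v_\lambda,u_\lambda) \ \le \ \tfrac\eps2\,q(v_\lambda) ,
\]
so \eqref{A2} gives $\|u_1-v_1\|\le C\sqrt\eps\,\|u\|_+$, uniformly in $n$. We apply Theorem~\ref{thm-Z} to a source that consists of $k$ pulses $\eps^{-1}P_Cf_j$ of duration $\eps$, and then let $\eps\to0$. For $w_1,\dots,w_{k-1}>0$ it follows that \eqref{Gw}, formed with $\hH'$, converges to
\[
\exp\Big(-\frac14\sum_j\la f_j,\Omega_R^{-1}P_Rf_j\ra-\frac12\sum_{j<l}\la f_j,\Omega_R^{-1}e^{-(w_j+\dots+w_{l-1})\Omega_R}P_Rf_l\ra\Big) .
\]
The functions \eqref{Gw} are analytic and bounded by $1$ for $\rRe w_j>0$. By Vitali's theorem they converge there. By \eqref{A2} and
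\[
\|(e^{-w\hH'}-e^{-w'\hH'})u\| \ \le \ 2|w-w'|^{1/2}\|u\|_+ ,
\]
they are equicontinuous on $\rRe w_j\ge0$. So the convergence extends to $w_j=i(t_j-t_{j+1})$, which is \eqref{mainlim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
A spectral cutoff changes $\Phi$ by $o(1)$ and achieves $\|\hH\Phi\|\to0$. As $|X-x|$ is bounded, the distribution of $X$ converges to a probability measure $\nu$ along a subsequence. By \eqref{X2}, that of $x$ converges to $\rho_R*\nu$.

Fix $\cO$ and take the partition of unity used in \eqref{pieces}. If $\eps_n\to0$ slowly, Lemma~\ref{lem-cons} and tightness give
\[
\la\Phi,\cO\Phi\ra \ = \ \sum_j\big\la g_j(X)\Phi,\;\cO\,g_j(X)\Phi\big\ra+o(1) .
\]
By \eqref{pieces}, we may discard pieces of total weight $o(1)$ so that the energies $q$ of the remaining normalized pieces tend to zero uniformly. Any sequence of such pieces with $z_j\to z$ is a vacuum sequence centered at $z$. By part (ii) and translation invariance, its expectation of $\cO$ tends to $\cW_{R,z}$. Since $\cW_{R,z}$ is continuous in $z$, the expectation in the $j$-th piece is $\cW_{R,z_j}+o(1)$, uniformly for $z_j$ in compact sets. The sum therefore converges to $\int\cW_{R,z}\,d\nu(z)$.
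\end{proof}

\end{document}
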